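\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf t}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Korn inequalities near $L^1$ and the rank of the kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The loss of integrability near $L^1$ in the Korn inequality for a first-order elliptic operator $\A u=\mathcal A(\nabla u)$ is shown to be governed by the least rank $r$ of a nonzero matrix in the kernel of $\mathcal A$. If $r=2j$, the best constant in $L^p$ grows, as $p\to1$, exactly like the $(j-1)$-fold iterated logarithm of $1/(p-1)$. The largest Orlicz space in which $\A u$ controls the $L^1$ norm of $\nabla u$ is then $L\log\cdots\log L$, with $j$ logarithms. If $r=2j+1$, the same iterated logarithms appear in upper and lower bounds, with powers $1/2$ and $1/3$ respectively.
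\end{abstract}

\maketitle

\section{Introduction}

Korn's inequality recovers the whole gradient of a vector field from a part of it. In elasticity and fluid mechanics, that part is the symmetric gradient $\mathcal Eu$ or its trace-free version $\mathcal E^Du$. More generally, it is given by an operator $\A u=\mathcal A(\nabla u)$, where $u:\R^n\to\R^m$ and $\mathcal A$ is a linear map on $\R^{m\times n}$. If the kernel $K$ of $\mathcal A$ contains no matrix of rank one, then $\A$ is elliptic, and Calder\'on--Zygmund theory yields
\begin{equation}\label{korn}
\|\nabla u\|_{L^p(\R^n)}\le C_p\|\A u\|_{L^p(\R^n)}
\end{equation}
for $u\in C_c^\infty(\R^n,\R^m)$, with $C_p\le C/(p-1)$ if $1<p\le2$. On a bounded open set $\Omega$, it also yields
\begin{equation}\label{orlicz}
\|\nabla u\|_{L^1(\Omega)}\le C\|\A u\|_{L^A(\Omega)}
\end{equation}
for $u\in C_c^\infty(\Omega,\R^m)$, with $L^A=L\log L$. Ornstein \cite{Or} proved that \eqref{korn} fails for $p=1$ unless $K=\{0\}$. It is natural to ask by how much it fails: how fast does $C_p$ grow, and which Orlicz spaces are admissible in \eqref{orlicz}?

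For $\mathcal E$ and $\mathcal E^D$ the answer is known. Conti, Faraco and Maggi \cite{CFM} obtained the failure in $L^1$ from a staircase laminate. After work of Breit and Diening \cite{BD} and Cianchi \cite{Ci}, all pairs of Orlicz spaces that support a Korn inequality for these two operators were characterized by Breit, Cianchi and Diening \cite{BCD}. In particular, $L\log L$ is optimal in \eqref{orlicz}. Their conditions remain sufficient for every elliptic operator \cite{Ste}.

Much less is known about necessity for other operators. The general proof of Ornstein's theorem by Kirchheim and Kristensen \cite{KK} gives no rate. Kazaniecki, Stolyarov and Wojciechowski \cite{KSW} conjectured, for operators on scalar functions, that the growth is never slower than $1/(p-1)$. Lower bounds of Bernstein type for certain families of partial derivatives are proved in \cite{KW}. Faraco and Guerra \cite{FG} gave a short proof by laminates in $\R^{2\times2}$. Cassese \cite{Ca1} obtained a quantitative form of Ornstein's theorem for all first-order operators in $\R^{2\times2}$, and for a class in higher dimensions that contains $\mathcal E$ and $\mathcal E^D$; see also \cite{Ca2} on the best constant for $\mathcal E$.

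This paper treats every first-order elliptic operator. The relevant invariant is
\begin{equation}\label{r}
r=\min\{\rank B: B\in K,\ B\ne0\}.
\end{equation}
The classical rate $1/(p-1)$ is attained only if $r=2$, and each increase of $r$ by two replaces the rate with its logarithm. For instance,
\[
C_p\approx\log\frac1{p-1}\quad\text{if }r=4,\qquad C_p\approx\log\log\frac1{p-1}\quad\text{if }r=6,
\]
as $p\to1$, and the optimal spaces in \eqref{orlicz} are $L\log\log L$ and $L\log\log\log L$. For even $r$ both questions are settled completely. For odd $r$ we determine the number of logarithms, but not their power.

We start from the method of \cite{BCD}, where sufficiency comes from a singular integral representation of $\nabla u$, and necessity from a staircase laminate stopped at a suitable height. For the lower bounds, we place a whole laminate for rank $r-2$ on each step of a staircase. This is a quantitative counterpart of the repeated blow-up in \cite{KK}. For the upper bounds, we apply the representation formula on ellipsoids whose shape changes from one scale to the next. Where $\A u$ looks like the image of a rank-one matrix, the ellipsoid is turned or flattened, and a convex potential pays for the move. Elsewhere the operator remains elliptic when the local value of $\A u$ is factored out, which is the observation behind \cite{DR}.

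Several devices are borrowed. The ellipsoids arise from adaptively chosen noisy observations of a random point, in the spirit of Eldan's stochastic localization \cite{El}. The use of the growth of the $L^1$ norm of a martingale to pay for errors is familiar from \cite{ASW}. Our test functions are modelled on Wilson's intrinsic square function \cite{Wi}.

\section{Function spaces and martingales}\label{spaces}

A Young function is a convex function $A:[0,\infty)\to[0,\infty]$ with $A(0)=0$ that is not constant on $(0,\infty)$. The Orlicz space $L^A(\Omega)$ carries the norm $\inf\{t>0:\int_\Omega A(|v|/t)\,dx\le1\}$. We set $p'=p/(p-1)$ and
\[
\ell_0(t)=t,\qquad \ell_{i+1}(t)=\log(e+\ell_i(t)).
\]
Matrices carry the Euclidean norm and scalar product. Since $|\mathcal AM|$ is comparable to $\dist(M,K)$, we assume that $\mathcal A$ is the orthogonal projection onto $K^\perp$. Constants $C,c>0$ depend only on $m,n,K$, and on $\Omega$ and $A$ where these occur. The symbol $\approx$ denotes two-sided bounds with such constants.

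If $r\ge3$, the complexification of $K$ contains no matrix of rank one, because the real and imaginary parts of such a matrix have rank at most two. Thus $\A$ is $\mathbb C$-elliptic. By \cite{GR}, its nullspace is then a finite-dimensional space of polynomials, and for every ball $\mathcal B$ and smooth $u$ there is $\mathfrak p$ in this nullspace such that
\begin{equation}\label{poincare}
\|u-\mathfrak p\|_{L^{n/(n-1)}(\mathcal B)}\le C\|\A u\|_{L^1(\mathcal B)}.
\end{equation}

Let $(\F_k)$ be a filtration, with conditional expectations $\E_k$. An adapted sequence $(H_k)$ will be called Carleson, with constant $c$, if $\E_k\sum_{l\ge k}|H_l|^2\le c^2$ for every $k$. Summation by parts against the running maximum gives
\begin{equation}\label{carleson}
\E\sum_k|x_k||H_k|^2\le c^2\,\E\sup_k|x_k|
\end{equation}
for every adapted sequence $(x_k)$. The Cauchy--Schwarz inequality with weights $(\sum_{l\le k}|x_l|^2)^{1/2}$ then gives Fefferman's inequality
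\begin{equation}\label{fefferman}
\E\sum_k|x_k||H_k|\le 2c\,\E\Big(\sum_k|x_k|^2\Big)^{1/2}.
\end{equation}
For a martingale $Y$ in a Euclidean space with $Y_0=0$, put $\|Y\|_{H^1}=\E(\sum|Y_k-Y_{k-1}|^2)^{1/2}$. Davis' inequality and the duality of $H^1$ and BMO \cite{Ga} state that
\begin{equation}\label{davis}
\E\sup_k|Y_k|\approx\|Y\|_{H^1}\approx\sup\sum_k\E[(Y_k-Y_{k-1})\cdot H_k].
\end{equation}
The last supremum is taken over finite martingale difference sequences that are Carleson with constant $1$.

\section{Main results}\label{main}

Assume that $K\neq\{0\}$ and that the number $r$ in \eqref{r} is at least $2$. Set $j=\lfloor r/2\rfloor$, and let $C_p$ be the best constant in \eqref{korn}.

\begin{theorem}\label{thmLp}{\bf [Korn constants as $p\to1$]}
Let $1<p\le2$.
\par\noindent (i) If $r$ is even, then $C_p\approx\ell_{j-1}(p')$.
\par\noindent (ii) If $r$ is odd, then $c\,\ell_{j-1}(p')^{1/3}\le C_p\le C\,\ell_{j-1}(p')^{1/2}$.
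\end{theorem}

The Orlicz counterpart involves one more logarithm.

\begin{theorem}\label{thmOrlicz}{\bf [Korn inequalities from Orlicz spaces into $L^1$]}
Let $\Omega\subset\R^n$ be a nonempty bounded open set and $A$ a Young function. For $\theta>0$, consider the condition
\begin{equation}\label{cond}
\liminf_{t\to\infty}\frac{A(t)}{t\,\ell_j(t)^\theta}>0.
\end{equation}
\par\noindent (i) If $r$ is even, inequality \eqref{orlicz} holds for some $C$ and every $u\in C_c^\infty(\Omega,\R^m)$ if and only if \eqref{cond} holds with $\theta=1$.
\par\noindent (ii) If $r$ is odd, condition \eqref{cond} is sufficient with $\theta=1/2$ and necessary with $\theta=1/3$.
\end{theorem}

\begin{remark}
The rate $1/(p-1)$ and the space $L\log L$ are therefore optimal exactly when $r=2$. This is the case of $\mathcal E$ and $\mathcal E^D$, in agreement with \cite{BCD}. For odd $r$ we leave the exact power open, and we do not claim that it depends on $r$ alone.
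\end{remark}

\begin{example}
Let $m=n$ and $\A u=\nabla u-\frac1n(\Div u)I$. Then $K=\R I$ and $r=n$. In $\R^4$,
\[
\|\Div u\|_{L^p}\le C\log(e+p')\,\big\|\nabla u-\tfrac14(\Div u)I\big\|_{L^p}\qquad(1<p\le2),
\]
the factor $\log(e+p')$ is sharp, and $L\log\log L$ is optimal in \eqref{orlicz}. Every further two dimensions add one logarithm to both statements.
\end{example}

\begin{example}
In $\R^4$, let $\A u$ consist of $\mathcal Eu$ and the self-dual part of $\nabla u-(\nabla u)^T$. Every nonzero anti-self-dual matrix is invertible, so $r=4$. Adding these three components to $\mathcal Eu$ thus lowers the Korn constant from $p'$ to $\log(e+p')$.
\end{example}

\begin{example}
Applying the first example to $u=\nabla\phi$ bounds $\|\Delta\phi\|_{L^p}$ by $C\,\ell_{\lfloor n/2\rfloor-1}(p')$ times the $L^p$ norm of the trace-free Hessian of $\phi$. For $n\ge4$ this is far below the rate expected in \cite{KSW}.
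\end{example}

\section{Representation formulas and Korn inequalities in moving frames}\label{upper}

Throughout this section $r\ge3$. We set $f(N)=\ell_{j-1}(N)$ if $r$ is even, and $f(N)=\ell_{j-1}(N)^{1/2}$ if $r$ is odd. All our upper bounds derive from the following estimate.

\begin{theorem}\label{key}
Let $\mathcal B$ be a ball, $u\in W_0^{1,2}(\mathcal B,\R^m)$, $N\ge1$ and $\sigma>0$. Then
\begin{equation}\label{keyineq}
\int_{\mathcal B}|\nabla u|\,dx\le Cf(N)\int_{\mathcal B}\Big(|\A u|+\frac1N|\A u|\log_+\frac{|\A u|}\sigma+\sigma\Big)dx.
\end{equation}
\end{theorem}

The proof is given at the end of the section, after four lemmas. Lemma \ref{frames} is finite-dimensional, and explains where $f$ comes from. Lemma \ref{repr} is the representation formula. Lemmas \ref{budget} and \ref{tests} apply these two results along a martingale.

Fix $N$, write $f=f(N)$, and let $h=\lceil r/2\rceil-1$, so that $r-2h\in\{1,2\}$. Call an index $i$ exceptional if $r$ is odd and $i=h$. Let $\mathbb D=\{1,4^{-1},4^{-2},\dots\}$. For $1\le i\le h$, let $\kappa_i$ be the largest element of $\mathbb D$ not exceeding $1/\ell_{i-1}(N)$, or not exceeding $1/f$ if $i$ is exceptional. Put $\kappa_{h+1}=1$. Then
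\begin{equation}\label{kappa}
\kappa_1\le f/N,\qquad \kappa_{i+1}\log(1/\kappa_i)\le Cf\quad(1\le i\le h).
\end{equation}
Given $\rho_1,\dots,\rho_h\in\mathbb D$, set $\lambda_i=\mu_i=\sqrt{\rho_i}$, except that $\lambda_i=\rho_i$ and $\mu_i=1$ if $i$ is exceptional. Set also $\lambda_0=0$, and $\rho_i=\lambda_i=\mu_i=1$ for $i>h$. A \emph{frame} is a tuple $s=(U,V,\rho_1,\dots,\rho_h)$, with $U\in O(m)$ and $V\in O(n)$, such that
\begin{equation}\label{floor}
\rho_i\ge\max\{\kappa_i,\lambda_{i-1}\}\qquad(1\le i\le h).
\end{equation}
For $i\le h$ we then have
\begin{equation}\label{order}
\rho_i=\lambda_i\mu_i,\qquad\lambda_i\le\mu_i\le\rho_{i+1}\le\lambda_{i+1},\qquad\mu_i\le Cf\lambda_i.
\end{equation}
Define
\[
P_s=\diag(\lambda_1,\dots,\lambda_m)U^T,\quad Q_s=V\diag(\mu_1,\dots,\mu_n),\quad\|M\|_s=\min_{B\in K}|P_s(M-B)Q_s|.
\]

A subspace $L\subset\R^{m\times n}$ is called $\varepsilon$-elliptic if $\dist(z,L)\ge\varepsilon|z|$ for all $z$ in the set $\mathcal R$ of matrices of rank at most one. At most $r-2$ rows and columns, taken together, are weighted in $P_sBQ_s$. If $0\ne B\in K$, deleting them from $U^TBV$ leaves a matrix of rank at least two. By compactness,
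\begin{equation}\label{unif}
c|B|\le\dist(P_sBQ_s,\mathcal R)\le|P_sBQ_s|\le|B|\qquad(B\in K).
\end{equation}
Hence $P_sKQ_s$ is $c$-elliptic for every frame.

\begin{lemma}\label{frames}
There are constants $\varepsilon>0$, $\Lambda\ge1$ and $C$, independent of $N$, and seminorms $F_s$ depending continuously on $s$, with the following properties. Each $F_s-\|\cdot\|_s$ is a seminorm, and $F_s(M)\le Cf|\mathcal AM|$. Moreover, for every frame $s$ and every matrix $M$, at least one of the following holds.
\par\noindent (a) There is a frame $s'$ such that $F_{s'}(M)\ge F_s(M)+\|M\|_s$, and $P_{s'}P_s^{-1}$, $Q_s^{-1}Q_{s'}$ and their inverses have operator norm at most $\Lambda$.
\par\noindent (b) The space $P_s(K+\R M)Q_s$ is $\varepsilon$-elliptic.
\par\noindent (c) $\|M\|_s\le C\kappa_1|\mathcal AM|$.
\end{lemma}

\begin{proof}
\emph{Step 1: seminorms.} Write $M_{il}$ for the entries of $U^TMV$, and $M^{(i)}$ for the block of its rows and columns of index at least $i$. Let $K^{(i)}=\{B^{(i)}:B\in K\}$. Let $\mathcal T_i$ be the space of such blocks that vanish outside their first row and column, and let $E_i\in\mathcal T_i$ have a single nonzero entry, equal to $1$, in the corner.

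If $0\ne B\in K$, then $\rank B^{(i)}\ge r-2(i-1)$. Thus $B\mapsto B^{(h+1)}$ is injective on $K$, and $K^{(i)}\cap\mathcal T_i=\{0\}$ for $i\le h$. By compactness, both facts hold with bounds uniform in $U$ and $V$. Set $\sn_i=\dist(M^{(i)},K^{(i)})$ for $i\le h+1$, and
\[
\st_i=\dist(M^{(i)},K^{(i)}+\R E_i),\qquad\sy_i=|\omega_i\cdot M^{(i)}|\qquad(i\le h),
\]
where $\omega_i$ is the normalized projection of $E_i$ onto $(K^{(i)})^\perp$. These are seminorms of $M$ that vanish on $K$. They are Lipschitz in $(U,V)$ with constant $C|M|$, and
\[
\sn_1=|\mathcal AM|,\qquad\sn_i^2=\sy_i^2+\st_i^2,\qquad\sn_{i+1}=\dist(M^{(i)},K^{(i)}+\mathcal T_i)\le\st_i.
\]
An element $B\in K$ attaining the distance $\st_i$ satisfies $|B|\le C|B^{(h+1)}|\le C(\st_i+|M^{(h+1)}|)$, and likewise for $\sn_i$. Hence
\begin{equation}\label{entries}
|M^{(i)}-M_{ii}E_i|\le C(\st_i+|M^{(h+1)}|),\qquad|M^{(i)}|\le C(\sn_i+|M^{(h+1)}|).
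\end{equation}
Put $\alpha_i=\rho_i\sn_i$ and $\alpha=\max_{i\le h+1}\alpha_i$. Choosing $M$ modulo $K$ so that $|M^{(h+1)}|=\sn_{h+1}$, we deduce that
\begin{equation}\label{size}
\|M\|_s\le C\max\{\alpha,\mu_1\st_1,\dots,\mu_h\st_h\}.
\end{equation}

\emph{Step 2: the potential.} Let $\lambda_i(\rho)$ be the value of $\lambda_i$ when $\rho_i=\rho$, and put
\[
\gamma_i=16h\sum_{\rho\in\mathbb D,\ \kappa_i\le\rho<\rho_i}\max\{\kappa_{i+1},\lambda_i(\rho)\}.
\]
By \eqref{kappa}, $\gamma_i\le Cf$. With $\Theta_i=\Theta^{h+1-i}f$, define
\[
F_s^0=\sum_{i=1}^h\big(\Theta_i\sy_i+(1-\rho_i)\sn_i+\gamma_i\sn_{i+1}\big).
\]
We shall choose $\eta>0$ small, then $\varepsilon_0>0$ small, then $\Theta$ large. It suffices to prove the three alternatives with (a) replaced by $F^0_{s'}(M)\ge F^0_s(M)+c\|M\|_s$. Indeed, one can then take $F_s=(2/c)F_s^0+\|\cdot\|_s$. We call $F^0_{s'}(M)-F^0_s(M)$ the gain.

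A \emph{rotation at level $i$} replaces $U,V$ by $UR,VR'$, where $R,R'$ are orthogonal and fix the first $i-1$ coordinate vectors. In $F_s^0$ it affects only $\Theta_i\sy_i$ and the \emph{inner terms}, namely $\gamma_i\sn_{i+1}$ and the summands of index greater than $i$. The coefficients of the inner terms add up to at most $C\Theta_i/\Theta$.

\emph{Step 3: small rotations.} We claim that if
\begin{equation}\label{rot}
\st_i\ge2\sn_{i+1}+\eta\lambda_i\sn_i,
\end{equation}
then a rotation at level $i$, compatible with the bound $\Lambda$, gains at least $\mu_i\st_i$.

View the rotation as acting on $E_i$, with $M^{(i)}$ and $K^{(i)}$ fixed. The infinitesimal variations of $E_i$, together with $E_i$, span $\mathcal T_i$. Therefore rotations of bounded speed move $\omega_i$, with unit speed, in any direction orthogonal to $\omega_i$ in the projection of $\mathcal T_i$ onto $(K^{(i)})^\perp$. The component of $M^{(i)}$ in this space of directions has length $(\st_i^2-\sn_{i+1}^2)^{1/2}\ge\st_i/2$. So for $0<\vartheta\le1$ there is a rotation, with $|R-I|+|R'-I|\le C\vartheta$, that increases $\sy_i$ by at least $\vartheta\st_i/2-C\vartheta^2\sn_i$.

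Next, write $M^{(i)}=bE_i+T$ modulo $K^{(i)}$, with $|T|=\st_i$ and $|b|\le C\sn_i$. The part $T$ changes each inner seminorm by at most $C\vartheta\st_i$. The part $bE_i$ contributes nothing to them before the rotation, and at most $C\vartheta^2\sn_i$ after it.

Take $\vartheta=c\eta\lambda_i$ with $c$ small. By \eqref{rot}, the gain is at least $\Theta_i\vartheta\st_i(1/4-C/\Theta)$. For large $\Theta$ this is at least $\mu_i\st_i$, by \eqref{order}. The matrices in (a) are bounded, because the weights of index at least $i$ lie in $[\lambda_i,1]$ and $\vartheta\le\lambda_i$. The claim follows.

If $\max_i\mu_i\st_i>3\alpha$, then \eqref{rot} holds at the maximizing index, by \eqref{order}. In this case (a) follows from \eqref{size}. From now on we may thus assume that $0<\|M\|_s\le C\alpha$; if $\|M\|_s=0$, then (a) holds with $s'=s$. Let $i$ be the smallest index with $\alpha_i=\alpha$.

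\emph{Step 4: changes of the weights.} Suppose first that $\rho_i/4<\max\{\kappa_i,\lambda_{i-1}\}$, which is always the case if $i=h+1$. If $i=1$, then $\rho_1=\kappa_1$ and (c) holds. If $i>1$, then $\rho_{i-1}<1$, for otherwise $\alpha_{i-1}\ge\alpha_i$. Multiply $\rho_{i-1}$ by $4$. Then, for $l=i,\dots,h$ in turn, multiply $\rho_l$ by $4$ if \eqref{floor} requires it. The result is a frame. Each multiplication lowers $(1-\rho_l)\sn_l$ by at most $3\alpha$ and does not lower $\gamma_l$. The first one raises $\gamma_{i-1}\sn_i$ by at least $4h\alpha$. The gain is at least $\alpha$, and (a) holds.

Otherwise $i\le h$, and dividing $\rho_i$ by $4$ produces a frame. Since $\max\{\kappa_{i+1},\lambda_i\}\le\rho_{i+1}$, the gain is at least $\frac34\alpha-16h\alpha_{i+1}$. So (a) holds if $\alpha_{i+1}\le\alpha/(64h)$. If \eqref{rot} holds, Step 3 gains at least $\mu_i\st_i\ge\eta\alpha$, and (a) holds again.

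\emph{Step 5: the remaining case.} We are left with
\begin{equation}\label{left}
\alpha_i=\alpha<64h\,\alpha_{i+1},\qquad\st_i<2\sn_{i+1}+\eta\lambda_i\sn_i.
\end{equation}
Since $\alpha_{i+1}\le\alpha_i$, \eqref{order} gives $\sn_{i+1}\le\lambda_i\sn_i$. Hence $\st_i\le3\lambda_i\sn_i$.

Suppose that $\dist(P_s(M-B)Q_s,\mathcal R)\ge\varepsilon_0\|M\|_s$ for all $B\in K$. If $z\in\mathcal R$ and $|z-P_s(tM-B)Q_s|=\delta$, then $\varepsilon_0|t|\|M\|_s\le\delta$. Thus $c|z|\le\dist(z,P_sKQ_s)\le(1+1/\varepsilon_0)\delta$, and (b) holds.

We may therefore assume, after changing $M$ by an element of $K$, that
\[
\dist(P_sMQ_s,\mathcal R)<\varepsilon_0\|M\|_s\le C\varepsilon_0\alpha.
\]
If $B$ attains the minimum defining $\|M\|_s$, then $|B|\le C\alpha$ by \eqref{unif}. Hence $|P_sMQ_s|\le C\alpha$, and all $2\times2$ minors of $P_sMQ_s$ are bounded by $C\varepsilon_0\alpha^2$. Also $|M^{(h+1)}|\le C\alpha\le C\st_i$. By \eqref{entries}, all entries of $M^{(i)}$ other than $M_{ii}$ are bounded by $C\st_i$.

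Assume that $\lambda_i\le\eta$. Then $|M_{ii}|\ge\sn_i-C\st_i\ge\sn_i/2$. The minors with corner $(i,i)$ give
\[
\tfrac12\alpha_i\alpha_{i+1}\le\rho_i\rho_{i+1}|M_{ii}||M^{(i+1)}|\le C\varepsilon_0\alpha^2+C\rho_i\rho_{i+1}\st_i^2\le C(\varepsilon_0+\eta)\alpha^2.
\]
In the last step we used \eqref{left}, $\sn_{i+1}\le\eta\sn_i$ and $\lambda_i^2\le\rho_i$. For small $\eta$ and $\varepsilon_0$ this contradicts \eqref{left}.

Hence $\lambda_i>\eta$. Now every rotation at level $i$ is compatible with a bound $\Lambda$ depending on $\eta$. The block $M^{(i)}$ lies within $C\varepsilon_0\eta^{-2}\sn_i$ of a matrix of rank at most one. Rotate this matrix into $\R E_i$. Afterwards $\st_i\le C\varepsilon_0\eta^{-2}\sn_i$, whereas beforehand $\st_i\ge\sn_{i+1}\ge c\eta^2\sn_i$. If $\varepsilon_0$ is small, $\sy_i=(\sn_i^2-\st_i^2)^{1/2}$ increases by at least $c\eta^4\sn_i$. The inner terms lose at most $C\Theta_i\sn_i/\Theta$. For large $\Theta$ the gain is at least $\sn_i\ge\alpha$, and (a) holds.
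\end{proof}

We decrease $\varepsilon$, if necessary, so that every $P_sKQ_s$ is $\varepsilon$-elliptic.

\begin{lemma}\label{repr}
Let $L$ be $\varepsilon$-elliptic. There are convolution operators $T$ and $R$, with kernels supported in the unit ball, such that
\begin{equation}\label{reprf}
\int\nabla v\cdot\Psi\,dx=\int\nabla v\cdot T\Psi\,dx+\int\nabla v\cdot R\Psi\,dx
\end{equation}
for all $v\in C_c^\infty(\R^n,\R^m)$ and all locally $C^{1/2}$ matrix fields $\Psi$. The field $T\Psi$ takes values in $L^\perp$, and
\[
\|T\Psi\|_{C^{1/2}(\mathcal B(x,1))}\le C\|\Psi\|_{C^{1/2}(\mathcal B(x,3))}.
\]
The kernel of $R$ has $C^2$ norm at most $C$. Both operators depend continuously on $L$.
\end{lemma}

\begin{proof}
Let $\mathcal A_L$ be the orthogonal projection onto $L^\perp$. The symbol of $\mathcal L=-\Div\mathcal A_L\nabla$ is bounded below by $\varepsilon^2|\xi|^2$. Since $n\ge3$, the fundamental matrix $\Gamma$ of $\mathcal L$ is homogeneous of degree $2-n$ and smooth away from $0$. Let $\chi$ be a smooth cutoff, supported in the unit ball and equal to $1$ near $0$. Then $v=(\chi\Gamma)*\mathcal Lv+R_0*v$, with $R_0$ smooth and supported in the unit ball. Differentiating and transposing gives \eqref{reprf}. The kernel of $T$ consists of second derivatives of $\chi\Gamma$, so its bound is the interior Schauder estimate. The constants are uniform because the $\varepsilon$-elliptic subspaces form a compact set.
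\end{proof}

By scaling and density, we may assume in Theorem \ref{key} that $\mathcal B$ is the unit ball and $u\in C_c^\infty(\mathcal B,\R^m)$. Write $a=\A u$. For $L=K$, the identity $u=\Gamma*\mathcal Lu$ gives $\|u\|_{L^1}\le C\|a\|_{L^1}$. Integrating by parts in the last term of \eqref{reprf}, we obtain
\begin{equation}\label{top}
\Big|\int\nabla u\cdot\Psi\,dx\Big|\le C\|\Psi\|_{C^{1/2}(\R^n)}\|a\|_{L^1}.
\end{equation}

Let $X,\zeta_1,\zeta_2,\dots$ be independent random vectors with density $\varphi(y)=c_ne^{-\sqrt{1+|y|^2}}$. Let $\tau>0$ satisfy $\Lambda^5\tau\le1/4$. We define frames $s_k$ and observations $Z_k$ recursively, and write $P_k,Q_k,\|\cdot\|_k$ for $P_{s_k},Q_{s_k},\|\cdot\|_{s_k}$. Start with $P_0=I$, $Q_0=I$ and $Z_0=0$. Put
\[
\F_k=\sigma(Z_1,\dots,Z_k),\qquad M_k=\E_k\nabla u(X),\qquad a_k=\mathcal AM_k,\qquad\beta_k=\|M_k\|_k.
\]
The time $k$ is of type (a), (b) or (c) according to the first alternative of Lemma \ref{frames} that holds for $(s_k,M_k)$. At times of type (a), let $s_{k+1}=s'$. This can be done in a Borel way, since the frames form a compact set and the conditions on $s'$ are closed. At other times let $s_{k+1}=s_k$. Finally, set
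\[
Z_{k+1}=X+\tau^{k+1}Q_{k+1}\zeta_{k+1}.
\]
Thus $s_{k+1}$ is $\F_k$-measurable. Let $L_k=K+\R M_k$ at times of type (b), and $L_k=K$ otherwise. Then $P_kL_kQ_k$ is always $\varepsilon$-elliptic.

By Bayes' formula, the conditional density of $X$ given $\F_k$ is
\[
w_k(x)=\mathrm{const}\cdot\prod_{l=0}^k\varphi\big(\tau^{-l}Q_l^{-1}(x-Z_l)\big).
\]
Put $|x|_k=\tau^{-k}|Q_k^{-1}x|$, so that $|x|_k\le\Lambda\tau|x|_{k+1}$. The logarithm of the product of the factors with $l<k$ is $\frac13$-Lipschitz for $|\cdot|_k$. Consequently,
\begin{equation}\label{weights}
w_k(x)\le e^{2|x-x'|_k}w_k(x'),\qquad\E_k(1+|X-Z_k|_k)^2\le C.
\end{equation}
In particular, $M_k\to\nabla u(X)$ in $L^1$.

\begin{lemma}\label{budget}
Let $d_k=\beta_k\mathbf 1_{\{k\text{ of type (a)}\}}+\E_k\|M_{k+1}\|_{k+1}-\|M_k\|_{k+1}$. Then $d_k\ge0$ and $\E\sum_kd_k\le Cf\|a\|_{L^1}$. Moreover, for every integer $J\ge1$,
\begin{equation}\label{Jsteps}
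\E_k\|M_{k+J}\|_k-\beta_k\le C_J\,\E_k\sum_{l=k}^{k+J-1}d_l.
\end{equation}
\end{lemma}

\begin{proof}
Jensen's inequality gives $d_k\ge0$. Applied to $F_{s_{k+1}}-\|\cdot\|_{k+1}$, and combined with Lemma \ref{frames}(a), it also gives
\[
\E_kF_{s_{k+1}}(M_{k+1})\ge F_{s_k}(M_k)+d_k.
\]
Since $\E F_{s_k}(M_k)\le Cf\,\E|a(X)|$, the bound for the sum follows.

Let $\varsigma$ be the first time of type (a) in $[k,k+J)$, or $k+J$ if there is none. The frame is constant up to time $\varsigma$, so $\E_k\|M_\varsigma\|_k-\beta_k=\E_k\sum_{k\le l<\varsigma}d_l$. On $\{\varsigma<k+J\}$ we have $\beta_\varsigma\le d_\varsigma$. Since $\E_l\beta_{l+1}\le\beta_l+\Lambda^2d_l$ for all $l$, on this event
\[
\E_\varsigma\|M_{k+J}\|_k\le\Lambda^{2J}\E_\varsigma\beta_{k+J}\le C_J\E_\varsigma\sum_{l=\varsigma}^{k+J-1}d_l.
\]
These two facts imply \eqref{Jsteps}.
\end{proof}

The norm dual to $|P_k\cdot Q_k|$ is $|G|_k^*=|P_k^{-T}GQ_k^{-T}|$. It changes by a factor of at most $\Lambda^2$ from one time to the next. For a matrix field $G$, let $[G]_k(x)$ be its $C^{1/2}$ norm on the ball $\{|x'-x|_k\le1\}$, computed with $|\cdot|_k$ and $|\cdot|_k^*$.

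A \emph{test sequence} is a finite sequence of random fields $G_k$, $k\ge0$, such that $G_k$ is $\F_k$-measurable and $\E_kG_k(X)=0$. Its norm is the least $t$ such that, for all $k$ and $x$,
\begin{equation}\label{testnorm}
[G_k]_k(x)\le t(1+|x-Z_k|_k),\qquad\E_k\sum_{l\ge k}[G_l]_l(X)^2\le t^2.
\end{equation}
Let $S$ be the supremum of $\sum_k\E[\nabla u(X)\cdot G_k(X)]$ over test sequences of norm at most $1$. Subtracting $\nabla u(Z_k)$ shows that the $k$-th term is at most $C\tau^k\|\nabla^2u\|_{L^\infty}$. Hence $S<\infty$. Define also the martingale
\[
Y_k=\sum_{l=1}^kP_l(M_l-M_{l-1})Q_l.
\]

\begin{lemma}\label{tests}
There are $\tau$ and $J$, independent of $N$ and $u$, for which the following hold.
\par\noindent (i) $\|Y\|_{H^1}\le CS$.
\par\noindent (ii) For every test sequence of norm at most $1$ there are finitely many $\F_{k+J}$-measurable matrices $H_k\perp L_k$, with $\E_kH_k=0$, such that $(|H_k|_k^*)$ is Carleson with constant $C$ for the filtration $(\F_{k+J})$, and
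\[
\sum_k\E[\nabla u(X)\cdot G_k(X)]\le\tfrac12S+C\|a\|_{L^1}+\sum_k\E[M_{k+J}\cdot H_k].
\]
\end{lemma}

\begin{proof}
In this proof, only the constants written $C_\tau$ depend on $\tau$, and no constant depends on $J$. When $k$ is fixed, we condition on $\F_k$. We use coordinates in which $|\cdot|_k$ and $|\cdot|_k^*$ are Euclidean, so that $\nabla u$ becomes the gradient field $P_k\nabla u\,Q_k$.

\emph{Step 1: averaging.} Let $G$ be an $\F_{k+1}$-measurable field with $[G]_{k+1}(x)\le1+|x-Z_{k+1}|_{k+1}$. Write $G(x;z)$ for its value when $Z_{k+1}=z$, and let $\varphi_{k+1}$ be the conditional density of $Z_{k+1}-X$. Set
\[
\bar G(x)=\int G(x;z)\varphi_{k+1}(x-z)\,dz.
\]
Then $\E_k[\phi(X)\cdot\bar G(X)]=\E_k[\phi(X)\cdot G(X)]$ for bounded fields $\phi$. Since $\log\varphi$ is Lipschitz,
\[
[\bar G]_{k+1}(x)\le C\int[G(\cdot\,;z)]_{k+1}(x)\varphi_{k+1}(x-z)\,dz.
\]
Covering by small balls shows that the $C^{1/2}$ norm of $\bar G$ on $\{|x'-x|_k\le3\}$ is at most $C_\tau$ times the average of $[\bar G]_{k+1}$ on $\{|x'-x|_k\le4\}$. Jensen's inequality and \eqref{weights} now give
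\begin{equation}\label{back}
\sup_x[\bar G]_k(x)\le C_\tau,\qquad\E_k[\bar G]_k(X)^2\le C_\tau\E_k[G]_{k+1}(X)^2.
\end{equation}

Let $(\tilde H_l)$ be a difference sequence as in \eqref{davis}. Apply this construction to the constant fields $P_l^T\tilde H_lQ_l^T$. We obtain a test sequence of norm at most $C_\tau$, whose pairing with $\nabla u$ is $\sum_l\E[(Y_l-Y_{l-1})\cdot\tilde H_l]$. This proves (i).

\emph{Step 2: the representation formula.} Now let $G=G_{k+1}$ be a term of a test sequence of norm at most $1$. Put $\Psi=\bar Gw_k$, which has integral zero. With the operators of Lemma \ref{repr} for the space $P_kL_kQ_k$, define
\[
G_k'=T\Psi/w_k,\qquad G_k''=R\Psi/w_k.
\]
Both fields have $\E_k$-mean zero at $X$, and the values of $G_k'$ are orthogonal to $L_k$. By \eqref{reprf},
\[
\E[\nabla u(X)\cdot G_{k+1}(X)]=\E[\nabla u(X)\cdot(G_k'+G_k'')(X)].
\]
By the bound for $T$, \eqref{weights} and the argument of Step 1, the field $G_k'$ satisfies \eqref{back} in place of $\bar G$.

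The field $G_k''$ is small. Indeed, since $\E_{k+1}G(X)=0$, the function $x'\mapsto G(x';z)\varphi_{k+1}(x'-z)w_k(x')$ has integral zero for almost every $z$. In $R\Psi(x)$ we may therefore replace the kernel $R(x-x')$ by $R(x-x')-R(x-z)$. This gives
\[
w_k(x)[G_k'']_k(x)\le C\iint|x'-z|_k\,\psi\,|G(x';z)|_k^*\,\varphi_{k+1}(x'-z)w_k(x')\,dx'dz,
\]
where $\psi=\mathbf 1_{\{|x-x'|_k\le2\}}+\mathbf 1_{\{|x-z|_k\le2\}}$. Here $|x'-z|_k\le\Lambda\tau|x'-z|_{k+1}$. Where $\psi\ne0$, \eqref{weights} gives $w_k(x')\le Ce^{|x'-z|_{k+1}/2}w_k(x)$. Therefore $\sup_x[G_k'']_k(x)\le C\tau$, and
\[
\iint|x'-z|_k^2\,\psi\,\varphi_{k+1}(x'-z)w_k(x')\,dx'dz\le C\tau^2w_k(x).
\]
Use the Cauchy--Schwarz inequality, and then integrate in $x$, noting that $\int\psi\,dx\le C$. We get
\[
\E_k[G_k'']_k(X)^2\le C\tau^2\,\E_k[G_{k+1}]_{k+1}(X)^2.
\]
Hence $(G_k'')$ is a test sequence of norm at most $C\tau$. Fix $\tau$ so that this is at most $1/4$.

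\emph{Step 3: passing to time $k+J$.} Put
\[
H_k=\E_{k+J}G_k'(X),\qquad G'''_{k+J}=G_k'-H_k.
\]
Then $H_k\perp L_k$ and $\E_kH_k=0$. The Carleson property follows from \eqref{back} for $G_k'$: use the uniform bound for the first $J$ terms, and the quadratic bound for the others.

For all $x,x'$ we have $|G_k'(x)-G_k'(x')|_k^*\le|x-x'|_k^{1/2}([G_k']_k(x)+[G_k']_k(x'))$. Converting to the norms of time $k+J$, with $q=(\Lambda^5\tau)^{J/2}\le2^{-J}$, we find that
\[
[G'''_{k+J}]_{k+J}(x)\le Cq\int(1+|x-x'|_{k+J})^{1/2}\big([G_k']_k(x)+[G_k']_k(x')\big)w_{k+J}(x')\,dx'.
\]
By \eqref{weights}, this is at most $C_\tau q(1+|x-Z_{k+J}|_{k+J})$. Jensen's inequality and the symmetry in $x,x'$ also yield
\[
\E_k[G'''_{k+J}]_{k+J}(X)^2\le Cq^2\,\E_k\big[(1+|\zeta_{k+J}|)[G_k']_k(X)^2\big]\le Cq^2\,\E_k[G_k']_k(X)^2,
\]
because $\zeta_{k+J}$ is independent of $X$ and $\F_k$. In the second condition of \eqref{testnorm}, use the pointwise bound for the first $J$ terms and the last estimate for the others. It follows that $(G_k''')$ is a test sequence of norm at most $C_\tau\sqrt J\,2^{-J}$. Fix $J$ so that this is at most $1/4$.

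The sequences $(G_k'')$ and $(G_k''')$ together contribute at most $S/2$. Moreover, $\E[\nabla u(X)\cdot H_k]=\E[M_{k+J}\cdot H_k]$. The remaining term, containing $G_0$, is at most $C\|a\|_{L^1}$ by \eqref{top}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix $\tau$ and $J$ as in Lemma \ref{tests}, and put $D=f\|a\|_{L^1}$. By \eqref{top}, $|M_0|\le CD$. If $l$ is the last time of type (a) before $k$, then $\beta_k\le\Lambda^2\beta_l+|Y_k-Y_l|$. If there is no such time, then $\beta_k\le\beta_0+|Y_k|$. Hence Lemmas \ref{budget} and \ref{tests}(i), together with \eqref{davis}, give
\begin{equation}\label{supbeta}
\E\sup_k\beta_k\le C(S+D).
\end{equation}
We estimate $\sum_k\E[M_{k+J}\cdot H_k]$ in Lemma \ref{tests}(ii), according to the type of $k$.

At times of type (a) we have $M_{k+J}\cdot H_k\le C\|M_{k+J}\|_k$ and $\beta_k\le d_k$. By Lemma \ref{budget}, these times contribute at most $CD$.

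At times of type (b) we have $\beta_k>0$, and $H_k$ is orthogonal to $K$ and to $M_k$. Let $\langle\cdot,\cdot\rangle_k$ be the scalar product of $\|\cdot\|_k$ on $\R^{m\times n}/K$, and put
\[
\Delta_k=\|M_{k+J}\|_k-\langle M_{k+J},M_k/\beta_k\rangle_k\ge0.
\]
The squared distance of $M_{k+J}$ from $\R M_k$ in this space is at most $2\|M_{k+J}\|_k\Delta_k$. Thus, for $0<\delta<1$,
\begin{equation}\label{young}
M_{k+J}\cdot H_k\le\delta^{-1}\Delta_k+C\delta\,\beta_{k+J}(|H_k|_k^*)^2.
\end{equation}
The expectation $\E_k\Delta_k$ is the left-hand side of \eqref{Jsteps}. By Lemma \ref{budget}, \eqref{carleson} and \eqref{supbeta}, these times contribute at most $C(\delta^{-1}D+\delta S)$.

At times of type (c), let $H_k^\parallel$ be the Euclidean projection of $H_k$ onto $\R a_k$. Since $|H_k\cdot a_k|\le\beta_k|H_k|_k^*$, we have $|H_k^\parallel|\le C\kappa_1|H_k|_k^*$. As $\rho_1\ge\kappa_1$, this implies $|H_k^\parallel|_k^*\le C|H_k|_k^*$. So \eqref{young} applies to $H_k-H_k^\parallel$, with the same outcome as before. Finally, $\E_kH_k^\parallel=0$, and hence
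\[
\E_k[M_{k+J}\cdot H_k^\parallel]=\E_k[(a_{k+J}-a_k)\cdot H_k^\parallel].
\]
By \eqref{fefferman} and \eqref{davis}, these terms contribute at most $C\kappa_1\E\sup_k|a_k|$.

Altogether, $S\le(\frac12+C\delta)S+C\delta^{-1}D+C\kappa_1\E\sup_k|a_k|$. Since $S$ is finite, a small $\delta$ gives
\begin{equation}\label{S}
S\le C\big(D+\kappa_1\E\sup_k|a_k|\big).
\end{equation}

It remains to recover $\nabla u$. Let $\Pi_k$ be the projection onto $K$ that is orthogonal for the norm $|P_k\cdot Q_k|$. By \eqref{unif}, $|\Pi_kM|\le C|P_kMQ_k|\le C|M|$. In particular, $|M_k-\Pi_kM_k|\le C|a_k|$. Write
\[
\Pi_kM_k=\Pi_0M_0+\sum_{l=1}^k\Pi_l(M_l-M_{l-1})+\sum_{l=0}^{k-1}\Pi_{l+1}(M_l-\Pi_lM_l).
\]
The first sum is a martingale whose differences are bounded by $C|Y_l-Y_{l-1}|$. Its $L^1$ norm is therefore at most $CS$. In the second sum, the $l$-th term vanishes unless $l$ is of type (a), and is then bounded by $C\beta_l\le Cd_l$. Letting $k\to\infty$, we obtain
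\[
\|\nabla u\|_{L^1}\le C\,\E|\nabla u(X)|\le C(S+D).
\]
Doob's weak-type inequality gives $\E\sup_k|a_k|\le\sigma+2\,\E[|a(X)|\log_+(2|a(X)|/\sigma)]$. Now \eqref{keyineq} follows from \eqref{S} and $\kappa_1\le f/N$.
\end{proof}

\section{Necessary conditions for Korn-type inequalities}\label{lower}

Let $r\ge2$. Set $g(N)=\ell_{j-1}(N)$ if $r$ is even, and $g(N)=\ell_{j-1}(N)^{1/3}$ if $r$ is odd. The lower bounds come from the following trial functions.

\begin{theorem}\label{trial}
Let $\Omega$ be a nonempty bounded open set. For every sufficiently large integer $N$ there is $u\in C_c^\infty(\Omega,\R^m)$ such that
\[
\|\A u\|_{L^\infty}\le C2^N,\qquad\|\A u\|_{L^1}\le C,\qquad\|\nabla u\|_{L^1}\ge c\,g(N).
\]
\end{theorem}

By a laminate we mean the final value of a finite matrix-valued martingale that starts at $0$, and in which every step splits the current value into two matrices whose difference has rank at most one. We use the following standard fact.

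\begin{lemma}[{\cite[Lemma 3.2]{MS}, \cite{CFM}}]\label{realize}
Let $W$ be a laminate with $|W|\le R$, and let $\mathcal Q$ be a cube. There are $u_i\in W_0^{1,\infty}(\mathcal Q,\R^m)$ with $|\nabla u_i|\le R+1$ such that $\int_{\mathcal Q}\Phi(\nabla u_i)\,dx\to|\mathcal Q|\,\E\Phi(W)$ for every continuous function $\Phi$.
\end{lemma}

For $M\in\R^{d\times d}$, write $\gamma(M)=\tr M/d$ and $\dev M=M-\gamma(M)I$. The next lemma raises the dimension by two.

\begin{lemma}\label{nest}
Let $W$ be a laminate in $\R^{d\times d}$ with $|W|\le R$, let $0<\delta\le1/R$, and let $N\ge1$ be an integer. There is a laminate $W'$ in $\R^{(d+2)\times(d+2)}$ such that $|W'|\le C_d2^N$ and
\begin{align*}
\E|\dev W'|&\le C_d\big(1+N\delta\,\E|\dev W|+N(\delta R)^{3/2}\big),\\
\E|\gamma(W')|&\ge\tfrac18N\delta\,\E|\gamma(W)|.
\end{align*}
\end{lemma}

\begin{proof}
Consider the rank-one matrices $Z(t)=\left(\begin{smallmatrix}t&1\\t^2&t\end{smallmatrix}\right)\oplus0$. Let $E_{21}$ be the matrix unit in position $(2,1)$. Then
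\begin{equation}\label{ident}
Z(t)+\delta(0\oplus W)=Z(t')+\delta\gamma(W)I+(t^2-t'^2)E_{21}+\delta(0\oplus\dev W),
\end{equation}
where $t'=t-\delta\gamma(W)$. Let $W_0,W_1,\dots$ be independent copies of $W$, and put $\nu=\lfloor1/(\delta R)\rfloor$.

First split $0$ into $\pm Z(0)$, and stop at $-Z(0)$. For $0\le k<N$, the surviving matrix has the form
\[
2^kZ(t_k)+b_kI+V_k,\qquad\text{with }t_0=b_0=0,\ V_0=0.
\]
Add $2^k\delta(0\oplus W_k)$ to it; this is a finite sequence of rank-one splittings. By \eqref{ident}, the result is $2^kZ(t_k')+b_{k+1}I+V_k'$, where
\begin{gather*}
t_k'=t_k-\delta\gamma(W_k),\qquad b_{k+1}=b_k+2^k\delta\gamma(W_k),\\
V_k'=V_k+2^k\big[(t_k^2-t_k'^2)E_{21}+\delta(0\oplus\dev W_k)\big].
\end{gather*}
Next add $\pm2^kZ(t_k')$, according to an independent fair coin. With the minus sign, stop at $b_{k+1}I+V_k'$. With the plus sign, continue with $t_{k+1}=t_k'$ and $V_{k+1}=V_k'$, unless $\nu$ divides $k+1$. In that case rewrite the same matrix with
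\[
t_{k+1}=0,\qquad V_{k+1}=V_k'+2^{k+1}(Z(t_k')-Z(0)).
\]
Stop after $N$ rounds, and call the final value $W'$. All the quantities $t_k,b_k,V_k$ are functions of the $W_l$ alone.

Each of $t_k$ and $t_k'$ is a sum of at most $\nu$ independent centered terms bounded by $\delta R$. So it is bounded by $1$, and its $L^1$ norm is at most $(\delta R)^{1/2}$. This gives $|W'|\le C_d2^N$. It also shows that the additions to $V$ in round $k$ have $L^1$ norm at most $2^ke_k$, where
\[
e_k=\delta\,\E|\dev W|+C(\delta R)^{3/2}+C(\delta R)^{1/2}\mathbf 1_{\{\nu\mid k+1\}}.
\]
The process stops in round $k$ with probability $2^{-k-2}$, and survives all rounds with probability $2^{-N-1}$. Hence $\E|\dev W'|\le C(1+\sum_{k<N}e_k)$. Since $N/\nu\le2N\delta R$, this is the first estimate.

The matrix $V_k'-V_k$ is trace-free. Thus, if the process stops in round $k$, then $\gamma(W')=x+2^k\delta\gamma(W_k)$, with $x$ independent of $W_k$. A centered variable $y$ independent of $x$ satisfies $\E|x+y|\ge\frac12\E|y|$. Summing over $k$ gives the second estimate.
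\end{proof}

\begin{proof}[Proof of Theorem \ref{trial}]
We first show, by induction on $r$, that for large $N$ there is a laminate $W$ in $\R^{r\times r}$ such that
\begin{equation}\label{lam}
|W|\le C2^N,\qquad\E|\dev W|\le C,\qquad\E|\gamma(W)|\ge c\,g(N).
\end{equation}

For $r=2$ we use the staircase of \cite{CFM,BCD}. Write $(x,y)$ for $\diag(x,y)$. Two splittings lead from $0$ to $(1,-1)$ with probability $1/4$. Then use
\[
(t,-t)=\tfrac13(t,t)+\tfrac23(t,-2t),\qquad(t,-2t)=\tfrac14(-2t,-2t)+\tfrac34(2t,-2t)
\]
for $t=1,2,\dots,2^{N-1}$, stopping at multiples of the identity. Each round is survived with probability $1/2$, and \eqref{lam} follows.

For $r=3$, apply Lemma \ref{nest} with $d=1$, $W=\pm1$ and $\delta=N^{-2/3}$. For $r\ge4$, take the laminate for $r-2$ with parameter $N'$, where $N'$ is the largest integer such that its bound $R=C2^{N'}$ is at most $N^{1/3}$. Then $N'\ge c\log N$, and Lemma \ref{nest} with $\delta=1/N$ gives \eqref{lam}.

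Now choose $B\in K$ of rank $r$, and write $B=B_1(I_r\oplus0)B_2$ with $B_1,B_2$ invertible. The map $W\mapsto B_1(W\oplus0)B_2$ is injective, preserves rank, and sends $\R I_r$ into $K$. Apply Lemma \ref{realize} to the image of $W$, on a cube compactly contained in $\Omega$. Extend by zero and mollify.
\end{proof}

\section{Proofs of the main results}

To pass from Theorem \ref{key} to norm inequalities we need a Calder\'on--Zygmund decomposition of $u$. It is the one used for Sobolev functions in \cite{Au}, with constants replaced by elements of the nullspace of $\A$.

\begin{lemma}\label{CZ}
Let $r\ge3$, $u\in C_c^\infty(\R^n,\R^m)$, $a=\A u$ and $\sigma>0$. Let $O$ be the set where the uncentered maximal function of $a$ exceeds $\sigma$, and put $I(\sigma)=\int_{\{|a|>\sigma/2\}}|a|\,dx$. Then $\sigma|O|\le CI(\sigma)$, and $u=v_\sigma+b_\sigma$, where $b_\sigma$ vanishes outside $O$ and
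\begin{gather*}
|\A v_\sigma|\le C\sigma,\qquad\A v_\sigma=a\ \text{ a.e. outside }O,\qquad\|\A b_\sigma\|_{L^1}\le CI(\sigma),\\
\|\nabla b_\sigma\|_{L^1}\le Cf(N)\Big(I(\sigma)+\frac1N\int|a|\log_+\frac{|a|}\sigma\,dx\Big)\quad\text{for all }N\ge1.
\end{gather*}
\end{lemma}

\begin{proof}
The bound for $|O|$ is the weak-type inequality. Take a Whitney covering of $O$ by balls $\mathcal B_i$ of radii $r_i$, such that the balls $2\mathcal B_i\subset O$ have bounded overlap. Let $(\chi_i)$ be a subordinate partition of unity with $|\nabla\chi_i|\le C/r_i$. The average of $|a|$ on $2\mathcal B_i$ is at most $C\sigma$. Let $\mathfrak p_i$ be given by \eqref{poincare} on $2\mathcal B_i$, and set
\[
b_i=\chi_i(u-\mathfrak p_i),\qquad b_\sigma=\sum_ib_i.
\]
Then $|\A b_i|\le|a|+C|u-\mathfrak p_i|/r_i$ on $\mathcal B_i$. By \eqref{poincare}, $\|\A b_i\|_{L^1}\le C\sigma|\mathcal B_i|$ and
\[
\int|\A b_i|\log_+\frac{|\A b_i|}\sigma\,dx\le C\int_{\mathcal B_i}\Big(|a|\log_+\frac{|a|}\sigma+\sigma\Big)dx.
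\]
Apply Theorem \ref{key} to each $b_i$ and sum. This gives the bounds for $b_\sigma$.

Outside $O$ we have $\A v_\sigma=a$ and $|a|\le\sigma$. On $\mathcal B_k$ we have $\A v_\sigma=\sum_i\mathcal A((\mathfrak p_i-\mathfrak p_k)\otimes\nabla\chi_i)$. If $\mathcal B_i$ meets $\mathcal B_k$, then $|\mathfrak p_i-\mathfrak p_k|\le Cr_k\sigma$ on $\mathcal B_k$, by \eqref{poincare} and the equivalence of norms on polynomials of bounded degree. Hence $|\A v_\sigma|\le C\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLp}]
The upper bound is classical if $r=2$ or $3/2\le p\le2$. Assume that $r\ge3$ and $p<3/2$. We have
\[
(|\nabla u|-\sigma)_+\le|\nabla b_\sigma|+|\nabla v_\sigma|^2/\sigma,
\]
and $\|\nabla v_\sigma\|_{L^2}\le C\|\A v_\sigma\|_{L^2}$ by Plancherel's theorem. Lemma \ref{CZ} with $N=p'$ therefore gives
\[
\int(|\nabla u|-\sigma)_+dx\le Cf(p')\Big(I(\sigma)+\frac1{p'}\int|a|\log_+\frac{|a|}\sigma\,dx\Big)+\frac C\sigma\int_{\{|a|\le\sigma\}}|a|^2dx.
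\]
Integrate against $p(p-1)\sigma^{p-2}d\sigma$ over $(0,\infty)$. The left-hand side becomes $\|\nabla u\|_{L^p}^p$. The three terms on the right become $\|a\|_{L^p}^p$ multiplied, respectively, by
\[
Cf(p')\,p\,2^{p-1},\qquad Cf(p'),\qquad C\frac{p(p-1)}{2-p}.
\]
Thus $C_p^p\le Cf(p')$, and so $C_p\le Cf(p')$.

For the lower bound, we may assume that $p$ is close to $1$, since $C_p\ge1$. Take $u$ from Theorem \ref{trial}, with $\Omega$ the unit cube and $N=\lceil p'\rceil$. Then $\|\A u\|_{L^p}^p\le C(C2^N)^{p-1}\le C$, while $\|\nabla u\|_{L^p}\ge c\,g(N)$. Hence $C_p\ge c\,g(p')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmOrlicz}]
\emph{Necessity.} Let $u$ be as in Theorem \ref{trial}, and let $t=C2^N$ be its bound for $|\A u|$. By convexity, $\|\A u\|_{L^A}\le\max\{1,CA(t)/t\}$. So \eqref{orlicz} implies that $A(t)/t\ge c\,g(N)$ for large $N$. Since $A(t)/t$ is nondecreasing, \eqref{cond} follows, with $\theta=1$ for even $r$ and $\theta=1/3$ for odd $r$.

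\emph{Sufficiency.} The case $r=2$ is the classical $L\log L$ estimate. Let $r\ge3$, and normalize so that $\|a\|_{L^A}=1$. Condition \eqref{cond} gives
\[
\int_\Omega|a|\,f(\log(e+|a|))\,dx\le C.
\]
In particular $\|a\|_{L^1}\le C$. Hence there are a ball $\mathcal B$ and a number $\sigma_0\ge e$, both independent of $u$, such that $v_\sigma$ is supported in $\mathcal B$ for $\sigma\ge\sigma_0$. Define $\sigma_i$ by $f(\log\sigma_i)=2^if(\log\sigma_0)$. Since $f(N)\le CN$, we have $\log\sigma_i\ge c2^i$.

The function $u_i=v_{\sigma_{i+1}}-v_{\sigma_i}$ satisfies $|\A u_i|\le C\sigma_{i+1}$ and $\|\A u_i\|_{L^1}\le CI(\sigma_i)$. By Plancherel's theorem it belongs to $W_0^{1,2}(\mathcal B,\R^m)$. Theorem \ref{key}, with $N=\log\sigma_{i+1}$ and $\sigma=1/\sigma_{i+1}$, yields
\[
\|\nabla u_i\|_{L^1}\le C2^i\big(I(\sigma_i)+1/\sigma_{i+1}\big).
\]
We have $v_\sigma=u$ for large $\sigma$, and $\|\nabla v_{\sigma_0}\|_{L^1}\le C\|\A v_{\sigma_0}\|_{L^2}\le C$. Consequently,
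\[
\|\nabla u\|_{L^1}\le C+C\int_\Omega|a|\sum_{i:\,\sigma_i<2|a|}2^i\,dx\le C+C\int_\Omega|a|\,f(\log(e+|a|))\,dx\le C.
\]
This is \eqref{orlicz}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Au} P. Auscher, On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\R^n$ and related estimates, \emph{Mem. Amer. Math. Soc.} \textbf{186} (2007), no. 871.
\bibitem{ASW} R. Ayoush, D. Stolyarov \& M. Wojciechowski, Sobolev martingales, \emph{Rev. Mat. Iberoam.} \textbf{37} (2021), 1225--1246.
\bibitem{BCD} D. Breit, A. Cianchi \& L. Diening, Trace-free Korn inequalities in Orlicz spaces, \emph{SIAM J. Math. Anal.} \textbf{49} (2017), 2496--2526.
\bibitem{BD} D. Breit \& L. Diening, Sharp conditions for Korn inequalities in Orlicz spaces, \emph{J. Math. Fluid Mech.} \textbf{14} (2012), 565--573.
\bibitem{Ca1} G. Cassese, Martingales, laminates and minimal Korn inequalities, arXiv:2512.02784.
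\bibitem{Ca2} G. Cassese, Korn's inequality from the viewpoint of calculus of variations, arXiv:2603.22431.
\bibitem{Ci} A. Cianchi, Korn type inequalities in Orlicz spaces, \emph{J. Funct. Anal.} \textbf{267} (2014), 2313--2352.
\bibitem{CFM} S. Conti, D. Faraco \& F. Maggi, A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions, \emph{Arch. Ration. Mech. Anal.} \textbf{175} (2005), 287--300.
\bibitem{DR} G. De Philippis \& F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} \textbf{184} (2016), 1017--1039.
\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} \textbf{23} (2013), 532--569.
\bibitem{FG} D. Faraco \& A. Guerra, Remarks on Ornstein's non-inequality in $\R^{2\times2}$, arXiv:2006.09060.
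\bibitem{Ga} A. M. Garsia, \emph{Martingale inequalities: seminar notes on recent progress}, Benjamin, Reading, 1973.
\bibitem{GR} F. Gmeineder \& B. Rai\c t\u a, Embeddings for $\A$-weakly differentiable functions on domains, \emph{J. Funct. Anal.} \textbf{277} (2019), 108278.
\bibitem{KSW} K. Kazaniecki, D. M. Stolyarov \& M. Wojciechowski, Anisotropic Ornstein noninequalities, \emph{Anal. PDE} \textbf{10} (2017), 351--366.
\bibitem{KW} K. Kazaniecki \& M. Wojciechowski, On Bernstein type quantitative estimates for Ornstein non-inequalities, arXiv:2206.13666.
\bibitem{KK} B. Kirchheim \& J. Kristensen, On rank one convex functions that are homogeneous of degree one, \emph{Arch. Ration. Mech. Anal.} \textbf{221} (2016), 527--558.
\bibitem{MS} S. M\"uller \& V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math.} \textbf{157} (2003), 715--742.
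\bibitem{Or} D. Ornstein, A non-inequality for differential operators in the $L_1$ norm, \emph{Arch. Ration. Mech. Anal.} \textbf{11} (1962), 40--49.
\bibitem{Ste} P. Stephan, Partial regularity for $\A$-quasiconvex functionals with Orlicz growth, arXiv:2412.09478.
\bibitem{Wi} M. Wilson, The intrinsic square function, \emph{Rev. Mat. Iberoam.} \textbf{23} (2007), 771--791.
\end{thebibliography}

\end{document}
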